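\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[text={425pt,665pt},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bn}{\mathbf n}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title[Prescribed singular sets]
{Prescribed singular sets for translation-invariant elliptic integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
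For every compact set $K\subset\R^m$, with $m$ even, we construct a smooth elliptic integrand on $\R^{m+5}$, independent of position, and a minimizing hypersurface whose singular set is diffeomorphic to $K\times(0,1)$. Thus arbitrary planar compact sets occur in $\R^7$. In higher dimensions, starting with $\R^{16}$, the integrand can be taken arbitrarily close to the Euclidean area. Prescribed fractal singular sets therefore require neither a variable metric nor any other spatial inhomogeneity of the functional.
\end{abstract}
\maketitle

\section{Introduction}

An \emph{integrand} on $\R^N$ is a positively one-homogeneous function $\Phi$, smooth and positive away from the origin, such that $D^2\Phi(v)$ is positive definite on $v^\perp$ for $v\ne0$. It defines the translation-invariant functional $\int_{\partial^*E}\Phi(\nu_E)$ on sets of finite perimeter. Our main result says that, up to a factor of an interval, the singular set of a minimizer can be any compact set.

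\begin{thm}\label{thm:main}
Let $m\ge2$ be even, let $N=m+5$, and let $K\subset B^m_1$ be compact. There are an integrand $\Phi$ on $\R^N$, a $\Phi$-minimizer $E$ in $B_1^N$, and a smooth embedding $\Theta:B_1^m\times(0,1)\to B_1^N$ such that
\begin{equation}\label{eq:main}
\Sing E=\Theta\big(K\times(0,1)\big).
\end{equation}
In particular, every number in $[1,N-4]$ is the Hausdorff dimension of such a singular set.
\end{thm}

Schoen, Simon and Almgren \cite{SSA} proved that $\mathcal H^{N-3}(\Sing E)=0$ for every minimizer. Morgan \cite{Mor} found an integrand on $\R^4$ for which the cone over the Clifford torus is minimizing, and cylinders over this cone have singular sets of dimension $N-4$. Further minimizing cones were obtained by Mooney and Yang \cite{MY}. Little is known about the structure of the singular set, largely because there is no monotonicity formula; see \cite{DM,DR}.

Almgren asked whether the singular set of an area minimizer can be a set of Cantor type, possibly of non-integer dimension \cite[Problem~5.4]{Bro}. Simon \cite{Sim} constructed stable minimal hypersurfaces whose singular set is an arbitrary closed subset of a linear subspace. Liu \cite{Liu1} answered Almgren's question for minimizing currents of higher codimension, and has also treated area-minimizing hypersurfaces of Simon's type \cite{Liu2}. These constructions use a smooth Riemannian metric adapted to the prescribed set, so the set is already present in the spatial dependence of the functional. They leave open whether such singular sets can be prescribed for a functional that is the same at every point of space. For the Euclidean area, Sz\'ekelyhidi \cite{Sz} showed that a minimal hypersurface cannot approach a cylinder $C\times\R$ over a regular, strictly stable and strictly minimizing cone to infinite order, as Simon's examples do, unless it is that cylinder.

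Theorem~\ref{thm:main} settles the translation-invariant question for smooth elliptic integrands in codimension one. The same phenomenon occurs in every $C^\infty$ neighborhood of the area.

\begin{thm}\label{thm:main2}
Let $m$ be a positive multiple of $4$, let $N=m+12$, and let $K\subset B_1^m$ be compact. For every $j\in\mathbb N$ and $\ep_0>0$, there are $\Phi$, $E$ and $\Theta$ as in Theorem~\ref{thm:main} that satisfy \eqref{eq:main} and
\[
\|\Phi-1\|_{C^j(\Sp^{N-1})}<\ep_0 .
\]
\end{thm}

\subsection{Settings}
A set $E$ of locally finite perimeter in an open set $\Omega$ is a \emph{$\Phi$-minimizer} in $\Omega$ if
\[
\int_{\partial^*E\cap U}\Phi(\nu_E)\,d\mathcal H^{N-1}\le\int_{\partial^*F\cap U}\Phi(\nu_F)\,d\mathcal H^{N-1}
\]
whenever $U$ is open and $E\triangle F\Subset U\Subset\Omega$. Here $\nu_E$ is the outer normal. Since boundaries are oriented, we do not require $\Phi(-v)=\Phi(v)$. The set $\Sing E$ consists of the points of $\partial E\cap\Omega$ near which $\partial E$ is not a smooth embedded hypersurface.

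For a smooth oriented hypersurface $\Sigma$ and any one-homogeneous $\phi$ that is smooth near the normals of $\Sigma$, put
\[
H_\phi=\dv_\Sigma\big(D\phi(\nu)\big).
\]
This expression is linear in $\phi$, and $H_\Phi=0$ is the Euler--Lagrange equation. Since $D^2\phi(\nu)\nu=0$, we have $H_\phi=\dv D\phi(\bn)$ on $\Sigma$ for every $C^1$ field $\bn$ that is a positive multiple of $\nu$ along $\Sigma$.

We write $\jp y=(1+|y|^2)^{1/2}$. A smooth function $h(y)$ is a \emph{symbol of order $\sigma$} if $|D^jh|\le C_j\jp y^{\sigma-j}$ for all $j$. We fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\subsection{Ideas of the construction}

As in \cite{Sim}, we start with a family of minimal cones along an axis, and replace the cone at the point $p$ by a smooth minimal hypersurface with a neck of size $\lambda(p)$. The function $\lambda$ vanishes exactly on $K$. This creates an error in the mean curvature, which has to be removed by changing a function of the normal alone.

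We therefore arrange that the normal determines the point. The axis is bent so that the normal records $p$, and a small forcing term bends the rays of each cone so that the normal also records the distance to the axis. Finally, we add one variable and pass to the cone over this hypersurface. For a cone, the error is absorbed by an explicit change of the integrand near the Gauss image.

Obtaining an autonomous equation by encoding the position in first derivatives is a technique of Tran and Yu \cite[Lemma~2.1]{TY} for Hamilton--Jacobi equations. Finding the integrand after the hypersurface has been chosen is a technique of Mooney \cite{Moo}. Minimality is proved by sub-calibration, following De Philippis and Paolini \cite{DP}.

\subsection*{Organization of the paper}
Section~\ref{sec:lift} contains the correction formula for cones and the criterion for minimality. In Section~\ref{sec:Sigma} we construct the cone, study its Gauss map, and prove Theorems~\ref{thm:main}--\ref{thm:main2}.

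\section{From cones to an autonomous integrand}\label{sec:lift}

Write points and vectors of $\R^N=\R\times\R^{N-1}$ as $z=(z_0,z')$ and $v=(v_0,v')$.

\begin{lem}\label{lem:lift}
Let $\Sigma\subset\{z_0>0\}$ be a smooth oriented hypersurface that is invariant under positive dilations, and let $\Sigma_1=\Sigma\cap\{z_0=1\}$. Suppose that $\gamma=\nu'/|\nu'|$ is a diffeomorphism from $\Sigma_1$ onto an open subset of $\Sp^{N-2}$. For $\beta\in C^\infty(\Sigma_1)$ define
\begin{equation}\label{eq:phi}
\phi(v)=\beta(z)\,v\cdot z,\qquad z=\gamma^{-1}(v'/|v'|).
\end{equation}
Then $H_\phi=(N-2)\beta$ on $\Sigma_1$.
\end{lem}

\begin{proof}
At $v=\nu(z)$ we have $v\cdot z=0$ because $\Sigma$ is a cone, and $v\cdot dz=0$ because $z$ moves in $\Sigma$. Hence $D\phi(\nu(z))=\beta(z)z$ on $\Sigma_1$. The formula holds on all of $\Sigma$ once $\beta$ is extended to be homogeneous of degree $-1$. Therefore
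\[
H_\phi=(N-1)\beta+z\cdot\nabla\beta=(N-2)\beta.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:subcal}
Let $S$ be a relatively closed smooth submanifold of $\Omega$ of codimension at least two. Let $E$ have locally finite perimeter in $\Omega$ and smooth boundary in $\Omega\setminus S$. Suppose that $\widetilde\bn$ is a nowhere zero $C^1$ field on $\Omega\setminus S$ with $\widetilde\bn=\nu_E$ on $\partial E\setminus S$, and that $\dv D\Phi(\widetilde\bn)$ is nonpositive in $E$ and nonnegative outside $E$. Then $E$ is a $\Phi$-minimizer in $\Omega$.
\end{lem}

\begin{proof}
The field $X=D\Phi(\widetilde\bn)$ is bounded, and $X\cdot v\le\Phi(v)$ for all $v$ by convexity. Let $E\triangle F\Subset U\Subset\Omega$. Choose smooth $0\le\chi_i\le1$ vanishing near $S$, with $\chi_i\to1$ off $S$ and $\int_U|\nabla\chi_i|\to0$. The divergence theorem gives
\[
\int_{\partial^*F\cap U}\chi_i\Phi(\nu_F)-\int_{\partial^*E\cap U}\chi_i\Phi(\nu_E)
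\ge\int_U(1_F-1_E)\dv(\chi_iX)\ge-C\int_U|\nabla\chi_i|.
\]
Since $\mathcal H^{N-1}(S)=0$, we conclude by letting $i\to\infty$.
\end{proof}

\section{Construction of the cone \texorpdfstring{$\Sigma$}{Sigma}}\label{sec:Sigma}

\subsection{Cross-sections}
We first construct the objects that will be placed in the normal spaces of the axis. Let $k,l\ge1$. For $(x,y)\in\R^{k+1}\times\R^{l+1}$ write
\[
r=|x|,\qquad t=|y|,\qquad R=|(x,y)|,\qquad\omega=x/r,\qquad\hat y=y/t.
\]
Let $\psi$ be an integrand on $\R^2$ that is even in each variable. Then $\Psi(\eta,\zeta)=\psi(|\eta|,|\zeta|)$ is an integrand on any product of two Euclidean spaces. Indeed, the additional eigenvalues of its Hessian are $\psi_1/|\eta|$ and $\psi_2/|\zeta|$, which are positive.

A \emph{cross-section} consists of such a $\psi$, a function $f(y)$, and a field $\bn(x,y)$ with the following properties, for some $\kappa,\theta\in(0,1]$, $M\ge1$ and $c>0$.

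\begin{itemize}
\item[(C1)] The function $f$ is smooth and radial, $f(0)=1$, and $f-\kappa\jp y$ is a symbol of order $1-\theta$. Moreover,
\[
D^2f\ge c\jp y^{-M}I,\qquad f-y\cdot Df\ge c\jp y^{1-k-l}.
\]
\item[(C2)] The field $\bn$ is smooth and of unit length on $\{R>0\}$. On $\Gamma=\{r=f\}$ it is the normal pointing into $\{r>f\}$. There is a smooth zero-homogeneous field $\bn_0$ on $\{R>0\}$ such that
\[
|D^j(\bn-\bn_0)|\le C_jR^{-j-\theta}\qquad\text{for }R\ge\tfrac12 .
\]
This is required for $j\le1$ at all such points, and for every $j$ where $f/2\le r\le2f$.
\item[(C3)] Away from $\Gamma$ and the origin,
\[
\frac{r+f}{r-f}\,\dv D\Psi(\bn)\ge c\Big(|D\bn|+\frac1{r+f}\Big).
\]
\end{itemize}

By (C3), $H_\Psi=0$ on $\Gamma$, and hence also on the cone $\{r=\kappa t\}$. We identify radial functions with functions of $t$. Our first cross-section is asymptotic to the Clifford cone, as in \cite{Mor,MY}.

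\begin{lem}\label{lem:cliff}
There is a cross-section with $k=l=1$.
\end{lem}

\begin{proof}
\noindent{\bf Step 1 (The integrand).}
For a small $\alpha>0$ let
\[
G=r^2t^2(r^4+\alpha r^2t^2+t^4)^{-1/4},\qquad X_1=\frac{G_t}{rt},\qquad X_2=\frac{G_r}{rt}.
\]
The field $X_0=(X_1\omega,-X_2\hat y)$ is smooth, zero-homogeneous and divergence free on $\R^4\setminus\{0\}$. Put $\sigma=t/r$, $s=\sigma^2$ and $W=1+\alpha s+s^2$. Then
\[
X_1=\big(2+\tfrac32\alpha s+s^2\big)W^{-5/4},\qquad X_2(\sigma)=X_1(1/\sigma).
\]
Differentiation gives $X_1'(\sigma)=-\sigma\mathsf a(s)W^{-9/4}$ and $X_2'(\sigma)=\mathsf b(s)W^{-9/4}$, where
\begin{align*}
\mathsf a&=2\alpha+(6+\tfrac34\alpha^2)s+3\alpha s^2+s^3,\\
\mathsf b&=1+3\alpha s+(6+\tfrac34\alpha^2)s^2+2\alpha s^3 .
\end{align*}
Let $P(\sigma)=\sigma\mathsf a/\mathsf b$. The function $\mathsf b^2P'$ is a polynomial in $s$ of degree at most six, in which the coefficients of $1$ and $s^6$ equal $2\alpha$. For $\alpha=0$ it is
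\[
18s-29s^3+18s^5\ge\tfrac72(s+s^5).
\]
Thus $P'>0$ on $[0,\infty)$ when $\alpha>0$ is small.

As $(r,t)$ runs over the whole unit circle, $(X_1,X_2)$ traces a regular smooth closed curve, symmetric in both axes and in the diagonal. In the first quadrant its normal is parallel to $(1,P)$, and $P$ increases from $0$ to $\infty$. So the curve is convex and has positive curvature. Let $\psi$ be its support function. Then
\[
X_0=D\Psi(\bn_*),\qquad\bn_*=\frac{(\omega,-P\hat y)}{\sqrt{1+P^2}} .
\]
The field $\bn_*$ is smooth off the origin, since it is parallel to the nonvanishing polynomial field $(r^6\mathsf b\,x,-r^6\mathsf a\,y)$.

\medskip
\noindent{\bf Step 2 (The profile).}
Let $f'=P(t/f)$ and $f(0)=1$. This solution is smooth and even. The quotient $\sigma_0=t/f$ satisfies
\[
t\sigma_0'=\sigma_0\big(1-\sigma_0P(\sigma_0)\big).
\]
Since $P(1)=1$, it increases to $1$, and $1-\sigma_0$ is comparable to $t^{-1-P'(1)}$ for large $t$. The equation bounds all iterated derivatives $(t\partial_t)^j\sigma_0$, $j\ge1$, by multiples of $1-\sigma_0$. Also,
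\[
f''=P'(\sigma_0)\,\frac{1-\sigma_0P(\sigma_0)}f,\qquad f-tf'=f\big(1-\sigma_0P(\sigma_0)\big).
\]
As $P'(1)\to1/7$ when $\alpha\to0$, property (C1) holds with $\kappa=1$.

\medskip
\noindent{\bf Step 3 (The vector field).}
For a small $\ep>0$ define
\[
h=\frac{r^2-f^2}{r^2+f^2},\qquad\bn(x,y)=\bn_*\big(x,(1-\ep h)y\big).
\]
Property (C2) holds, with $\bn_0$ obtained by replacing $f$ with $t$. Set
\begin{align*}
Y&=-t\partial_tX_0=W^{-9/4}(s\mathsf a\,\omega,\ \sigma\mathsf b\,\hat y),\\
d&=\dv_x(X_1\omega)=r^{-1}W^{-9/4}\mathsf e,\qquad\mathsf e=s\mathsf a+W\big(2+\tfrac32\alpha s+s^2\big).
\end{align*}
Both $Y$ and $Rd$ are smooth and zero-homogeneous, and $d\ge c/R$. Using $\dv X_0=0$ and $|\nabla h|\le C/R$, we find
\begin{align}
\dv D\Psi(\bn)&=\ep h\,d\big(x,(1-\ep h)y\big)+\frac{\ep}{1-\ep h}\,Y\big(x,(1-\ep h)y\big)\cdot\nabla h\notag\\
&=\ep\,(hd+Y\cdot\nabla h)+O(\ep^2|h|/R).\label{eq:cliffdiv}
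\end{align}
Let $s_0=\sigma_0^2\in[0,1)$ and $\Pi(s)=s\mathsf a/\mathsf b$. We have $h=(s_0-s)/(s_0+s)$, $\nabla h=(1-h^2)(\omega/r,-f'\hat y/f)$ and $tf'/f=\Pi(s_0)$. Consequently
\[
Y\cdot\nabla h=-hd\,\mathcal R,\qquad
\mathcal R=\frac{4ss_0}{s+s_0}\cdot\frac{\mathsf b(s)}{\mathsf e(s)}\cdot\frac{\Pi(s)-\Pi(s_0)}{s-s_0}.
\]
For $\alpha=0$, the inequality $s_0(6+s_0^2)/(1+6s_0^2)\le7/(2\sqrt6)<3/2$ gives
\[
\mathcal R=\frac{4ss_0}{2+9s^2+2s^4}\Big(s^2+\frac{6+s_0^2}{1+6s_0^2}\Big)\le\frac{4s^3+6s}{2+9s^2+2s^4}.
\]
In the last fraction, the denominator exceeds the numerator by $2s^2(s-1)^2+7s^2-6s+2>0$. The fraction tends to zero at infinity, so $\sup\mathcal R<1$.

This persists for small $\alpha$, because $\mathcal R$ converges uniformly as $\alpha\to0$. Indeed, its first factor is at most $4$. The product of the other two is a cubic in $s$, with coefficients continuous in $(s_0,\alpha)$, divided by $\mathsf e\ge2+2s^4$. Fixing $\alpha$ and then $\ep$, we obtain (C3) from \eqref{eq:cliffdiv} and $|D\bn|\le C/R$.
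\end{proof}

For the area we use a leaf of the classical foliation around a Lawson cone \cite{BDG,HS}. The dimensions are chosen to keep the inequalities elementary.

\begin{lem}\label{lem:area}
There is a cross-section with $k=2$, $l=7$ and $\Psi(v)=|v|$.
\end{lem}

\begin{proof}
Let $f$ be the smooth even solution, near $t=0$, of the minimal surface equation
\[
f''=(1+f'^2)\Big(\frac2f-\frac{7f'}t\Big),\qquad f(0)=1;
\]
see \cite{BDG,Sim}. Then $f''(0)=1/4$. Put $s=f'^2$, $\Lambda=7ff'/t$, $a=2-\Lambda$ and $b=2-7s$. We have $f''=(1+s)a/f$, $(a,b)(0)=(\frac14,2)$, and
\[
ta'=b-(10-b)a,\qquad tb'=-2(9-b)\,\frac{2-b}{2-a}\,a .
\]
We claim that, for $t>0$,
\begin{equation}\label{eq:trap}
0<a\le\tfrac14,\qquad4a<b<10a,\qquad b<2 .
\end{equation}
While $a>0$, the function $b$ decreases. If $b<2$ and $a\ge\frac14$, then $a'<0$. On the line $b=4a$ we have $t(b-4a)'\ge a(6-2b)>0$, and on the line $b=10a$ we have $t(b-10a)'=tb'-10ab<0$. The point $(0,0)$ is an equilibrium and is never reached. This proves \eqref{eq:trap}, and shows that $f$ is global.

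For $t\ge1$ it follows that $\theta\le-tb'/b\le9/2$ for some $\theta\in(0,1]$. Thus $ct^{-9/2}\le b\le Ct^{-\theta}$, and the system bounds every $(t\partial_t)^j(a,b)$ by a multiple of $b$. Since
\[
\frac ft=\frac{2-a}{\sqrt{7(2-b)}},\qquad f-tf'=f\,\frac{b-a}{2-a},
\]
property (C1) holds with $\kappa=\sqrt{2/7}$.

Let $U=(r^4-f^4)/4$ and $\bn=DU/|DU|$. Then (C2) holds, with $\bn_0$ parallel to $(r^2x,-\kappa^4t^2y)$. We have $|DU|^2=r^6+sf^6$, and the equation for $f$ gives
\[
|DU|^3\dv\bn=(r^2-f^2)\big[2r^6+s(\Lambda-5)r^2f^2(r^2+f^2)+s\Lambda f^6\big].
\]
Since $\Lambda\ge7/4$, the bracket is at least
\[
br^6+\tfrac s4\big(28r^6-13r^4f^2-13r^2f^4+7f^6\big).
\]
This is at least $c|DU|^2$, because $b+7s=2$ and
\[
7w^3-13w^2-13w+28=\big(w-\tfrac{13}8\big)^2\big(7w+\tfrac{39}4\big)+\tfrac{13}{64}w+\tfrac{577}{256}.
\]
So the left side of (C3) is at least $c(r+f)^2/|DU|$. The bounds $|D\bn|\le C(r+f)^2/|DU|$ and $|DU|\le C(r+f)^3$ complete the proof.
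\end{proof}

\subsection{The approximate solution}
Fix one of the two cross-sections and put $N=m+k+l+3$. Choose symmetric $m\times m$ matrices $A_1,\dots,A_{k+1}$ with
\[
A_iA_j+A_jA_i=2\delta_{ij}I .
\]
They are traceless. For $k=1$ and even $m$, take direct sums of the two real Pauli matrices. For $k=2$ and $4\mid m$, take direct sums of the three Pauli matrices acting on $\mathbb C^2=\R^4$. The matrix $A(\eta)=\sum\eta_iA_i$ is invertible for $\eta\ne0$.

For $p\in\R^m$ let $q_i(p)=\frac12A_ip\cdot p$ and $\iota(p)=(1,p,q(p))$. The \emph{axis} is the cone
\[
S=\{s\iota(p):s>0,\ p\in\R^m\}\subset\R^{m+k+2},
\]
which we identify with $S\times\{0\}\subset\R^N$. Its normal space in $\R^{m+k+2}$ at $s\iota(p)$ consists of the vectors
\begin{equation}\label{eq:normal}
\big(\eta\cdot q(p),\,-A(\eta)p,\,\eta\big),\qquad\eta\in\R^{k+1}.
\end{equation}
The mean curvature vector $\vec H_S$ vanishes at $p=0$. Let $e(p)$ be a linear isometry of $\R^{k+1}$ onto this normal space, smooth in $p$, with $e(0)\eta=(0,0,\eta)$. Then
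\[
Z(s,p,x,y)=s\big(\iota(p)+e(p)x,\ y\big)
\]
gives coordinates on a conical neighborhood of $z_*=(1,0,0,0)$, and $DZ(z_*)=I$. From now on $p$ lies in a fixed small ball.

Write vectors of $\R^N$ as $v=(\tau,\xi,\eta,\zeta)$, in the same splitting. Define
\[
\Phi_*(v)=\psi\big(|(\tau,\xi,\eta)|,|\zeta|\big),\qquad
g(v)=\tau-\tfrac12A(\eta)^{-1}\xi\cdot\xi\quad(\eta\ne0).
\]
The number $g(v)$ is the critical value of $p\mapsto v\cdot(\iota(p),0)$. Hence, at vectors normal to $S$ at $\iota(p)$,
\begin{equation}\label{eq:g}
g=0,\qquad Dg=(\iota(p),0).
\end{equation}
Fix $\ep>0$ and let $\Phi_0=\Phi_*+\ep g$. On each normal space of $S$, in the frame $e(p)\oplus I$, the function $\Phi_0$ agrees with $\Psi$ where $\eta\ne0$.

Next we choose the sizes of the necks. Fix a smooth $\varphi:\R^m\to[0,1]$ with $\{\varphi>0\}=B_1^m$. Call $\lambda=e^{-1/\mu}$ \emph{admissible} if $\mu\ge0$ is smooth and $|D^j\mu|\le j!\sup|D^j\varphi|$ for all $j\ge0$. We set $\lambda=0$ where $\mu=0$, and we allow $\lambda\equiv0$. For every compact $K'$ and $\delta\in(0,1)$ there is an admissible $\lambda$ with
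\begin{equation}\label{eq:lambda}
\{\lambda=0\}=K',\qquad\lambda\le e^{-1/\delta}.
\end{equation}
Indeed, write $\R^m\setminus K'=\bigcup_{i\ge1}B(p_i,r_i)$ with $r_i\le1$, and take
\[
\mu=\delta\sum_i2^{-i}e^{-1/r_i}\varphi\big((p-p_i)/r_i\big).
\]
Put
\[
\ell=\log(1/\lambda),\qquad\rho=(\lambda^2+|y|^2)^{1/2},\qquad u_0=\lambda f(y/\lambda),
\]
with $u_0=\kappa|y|$ where $\lambda=0$. Then $\ell\ge1$, $|D^j\ell|\le C_j\ell^{j+1}$, and $u_0$ is comparable to $\rho$.

We use families, indexed by the admissible $\lambda$, of smooth functions $h(p,\omega,y)$ on $\{\omega\in\Sp^k,\ |y|\le2,\ \rho>0\}$. \emph{All constants are independent of $\lambda$.} In the following definitions, $C$ may depend on the orders $a,b,i$ of differentiation.
\begin{itemize}
\item $h\in\cA^j$ if $|\partial_p^a\partial_\omega^b\partial_y^ih|\le C(1+|\log\rho|)^C\rho^{j-i}$ for all $a,b,i$.
\item $h\in\cN^j$ if $h=0$ where $\lambda=0$, and there is $\vartheta\in(0,1)$ such that $|\partial_p^a\partial_\omega^b\partial_y^ih|\le C\ell^C(\lambda/\rho)^\vartheta\rho^{j-i}$ for all $a,b,i$.
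\item $h\in\cP^j$ if $h$ is the sum of an element of $\cN^j$ and finitely many terms $B(p,\omega,y/\rho)\rho^j(\log\rho)^i$, $i\ge0$, with $B$ smooth and independent of $\lambda$.
\end{itemize}
A function satisfying the estimates of $\cN^j$ on $\{\lambda>0\}$ extends smoothly by zero to $\{\rho>0\}$. These estimates say that $\lambda^{-j}h(p,\omega,\lambda Y)$ and its derivatives in $(p,\omega)$ are symbols of order $j-\vartheta$ in $Y$, with bounds polynomial in $\ell$. In particular, (C1) gives
\begin{equation}\label{eq:u0}
\partial_p\rho,\quad u_0-\kappa\rho,\quad\partial_pu_0,\quad u_0-y\cdot\partial_yu_0\ \in\cN^1 .
\end{equation}
We shall use the following elementary rules.
\begin{itemize}
\item[(i)] We have $\cP^j\subset\cA^j$, since $\ell^C(\lambda/\rho)^\vartheta\le C'(1+|\log\rho|)^C$. Orders add under multiplication, and $\cA^i\cN^j\subset\cN^{i+j}$. The operators $\partial_p$, $\partial_\omega$ and $\rho\partial_y$ preserve each class.
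\item[(ii)] A smooth function of elements of the form $B(p,\omega,y/\rho)+\cN^0$, whose values lie in a compact subset of its domain, is again of this form.
\item[(iii)] An element of $\cP^j$ that vanishes for $\lambda\equiv0$ lies in $\cN^j$. Indeed, its coefficients $B$ are then divisible by $1-|y/\rho|^2=\lambda^2/\rho^2$.
\end{itemize}

A function $u(p,\omega,y)$ comparable to $\rho$ determines, for small $\rho>0$, the cone
\[
\Sigma=Z\big(\{r=u\}\big),
\]
which we orient towards $\{r>u\}$. Let $H[u]$ be the value of $H_{\Phi_0}$ on $\Sigma$ at $s=1$.

\begin{prop}\label{prop:formal}
There are $\rho_0,b_0>0$, a smooth map $\mathbf b(p)$ with $\mathbf b(0)=0$, and a family $u$ such that
\begin{equation}\label{eq:u}
u-u_0-\big(b_0+\mathbf b(p)\cdot\omega\big)\rho^2\in\cN^2+\cA^3,
\end{equation}
and $H[u]\in\cA^j$ on $\{\rho\le\rho_0\}$ for every $j$.
\end{prop}

\begin{proof}
For fixed $p$, let $H_\Psi[u]$ denote $H_\Psi$ on the hypersurface $\{r=u\}$ of $\R^{k+l+2}$. Then $H_\Psi[u_0]=0$. Let $L$ be the linearization of $H_\Psi[\,\cdot\,]$ at $u_0$. By (i) and (ii), it maps $\cP^{j+2}$ to $\cP^j$.

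\medskip
\noindent{\bf Step 1 (The linear equation).}
Let $j\ge0$. We show that the equation $Lw=h$ on $\{|y|\le1\}$ has a solution $w\in\cN^{j+2}$ for each $h\in\cN^j$, and a solution $w\in\cP^{j+2}$ for each $h\in\cP^j$.

For $\lambda=1$ we have $Lw=-\mathcal J(w/\jp{Df})$, where
\[
\mathcal J=\dv_\Gamma\big(D^2\Psi(\nu)\nabla\,\cdot\,\big)+\operatorname{tr}\big(D^2\Psi(\nu)\,\mathrm{II}^2\big)
\]
is the Jacobi operator of $\Gamma$. It is elliptic and formally self-adjoint. By (C1), the manifold $\Gamma$, of dimension $n=k+l+1$, is asymptotically conical, and the coefficients of $\mathcal J$ converge with all rescaled derivatives to those of the Jacobi operator of the cone. Let $H^i_\sigma$ be the weighted Sobolev space with squared norm $\sum_{a\le i}\int_\Gamma|R^{a-\sigma}\nabla^aw|^2R^{-n}$. The theorem of Lockhart and McOwen \cite{LM} states that, for such an operator, $\mathcal J:H^2_\sigma\to H^0_{\sigma-2}$ is Fredholm for all $\sigma$ outside a discrete set.

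If such a $\sigma$ is positive, this map is onto. Indeed, an element $w$ of the annihilator of the range solves $\mathcal Jw=0$ and lies in $H^0_{2-n-\sigma}$. Interior estimates give $w=O(R^{2-n-\sigma})$. Dilations produce the Jacobi field $w_*=(f-y\cdot Df)/\jp{Df}$, and $w_*\ge cR^{2-n}$ by (C1). So $w/w_*$ tends to zero at infinity, and it vanishes by the maximum principle.

Given $h\in\cN^j$ with exponent $\vartheta$, choose a non-exceptional $\sigma\in(j+2-\vartheta,j+2)$. Apply one fixed bounded right inverse of $L|_{\lambda=1}$ to
\[
\lambda^{-j}\chi(\lambda|Y|)\,h(p,\omega,\lambda Y).
\]
It commutes with $\partial_p$. By interior estimates, the solution $\widehat w$ and its derivatives in $(p,\omega)$ are symbols of order $\sigma$, with bounds polynomial in $\ell$. Thus $w=\lambda^{j+2}\widehat w(p,\omega,y/\lambda)\in\cN^{j+2}$ is the required solution.

For $\lambda\equiv0$ the operator is
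\begin{equation}\label{eq:L0}
L_0=-c_0t^{-2}\big(Q(t\partial_t)+\Delta'\big),\qquad Q(\sigma)=\sigma(\sigma+n-2)+c_1 .
\end{equation}
Here $c_0,c_1>0$, and $\Delta'$ is a combination of the Laplacians of $\Sp^k$ and $\Sp^l$ with positive constant coefficients. For functions $t^{j+2}B(\log t)$, we have to invert $Q(j+2+\partial)+\Delta'$ on polynomials $B$ with coefficients in $C^\infty(\Sp^k\times\Sp^l)$. On the finite-dimensional kernel of $Q(j+2)+\Delta'$, this is a nonzero differential operator with constant coefficients, so it is surjective on polynomials. On the orthogonal complement, it is inverted by a finite Neumann series. Hence, for $h\in\cP^j$, there is $w\in\cP^{j+2}$ such that $h-Lw$ vanishes for $\lambda\equiv0$. By (iii), $h-Lw\in\cN^j$, and the first case applies.

\medskip
\noindent{\bf Step 2 (The recursion).}
Let $J'u$ and $J''u$ be the lists of the quantities $\rho^{a+i-1}\partial_p^a\partial_\omega^b\partial_y^iu$ with $a+b+i\le2$, where $a=0$ in $J'$ and $a\ge1$ in $J''$. Put $V=r-u$. In the coordinates $Z$, the expression $\dv D\Phi_0(\nabla V)$ is affine in the second derivatives of $V$, with coefficients that are smooth in the point and in the first derivatives. Therefore
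\[
\rho H[u]=F(p,\omega,y/\rho,J'u;\ \rho,J''u),
\]
where $F$ is smooth near the compact closure of the set of values $(p,\omega,y/\rho,J'u_0;0,0)$. When the last two arguments vanish, only derivatives of $\Phi_0$ along the normal space of $S$ appear. Thus
\[
F(p,\omega,y/\rho,J'u;\ 0,0)=\rho H_\Psi[u].
\]

Substitute a formal sum $u_0+\sum_{j\ge1}u_j$ with $u_j\in\cP^{j+1}$. Then $J'u_j\in\cP^j$, and each entry of $J''u_j$ lies in $\cP^{j+1}$ or $\cP^{j+2}$. This also holds for $j=0$. Expand $F$ by Taylor's formula about $(p,\omega,y/\rho,J'u_0;0,0)$. The term of order zero vanishes. By (i) and (ii), the term of order $j\ge1$ has the form
\[
\rho\,(Lu_j+h_j),\qquad h_j\in\cP^{j-1},
\]
where $h_j$ depends only on $u_0,\dots,u_{j-1}$. By Step 1 we can solve $Lu_j=-h_j$ successively. Taylor's remainder then gives $\rho H[u_0+\dots+u_j]\in\cA^{j+1}$ for small $\rho$.

\medskip
\noindent{\bf Step 3 (The first correction).}
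We compute $h_1$ for $\lambda\equiv0$. The cone determined by $u_0$ is then $\{\mathsf r=\kappa t\}$, where $\mathsf r$ is the distance to $S$ in $\R^{m+k+2}$ and $t$ is the norm in $\R^{l+1}$. The gradient of $\mathsf r-\kappa t$ is normal to $S$ at $\iota(p)$. With $\psi_1,\psi_2$ evaluated at $(1,\kappa)$, formula \eqref{eq:g} gives
\[
H[u_0]=\psi_1\Delta\mathsf r-\psi_2\frac lt+\ep\dv\big(\iota(p),0\big).
\]
At $s=1$ we have
\[
\Delta\mathsf r=\frac k{\mathsf r}-\vec H_S\cdot e(p)\omega+O(t),\qquad\dv\big(\iota(p),0\big)=m+O(t).
\]
The singular terms cancel because $H_\Psi[u_0]=0$. By (iii),
\[
h_1-\ep m+\psi_1\vec H_S\cdot e(p)\omega\in\cN^0 .
\]
Linear functions of $\omega$ come from translations, so they are annihilated by $L_0$. Hence \eqref{eq:L0} gives
\[
L_0\big((b_0+\mathbf b\cdot\omega)t^2\big)=-c_0(2n+c_1)b_0-2nc_0\,\mathbf b\cdot\omega .
\]
By Step 1, we may therefore choose $u_1\in(b_0+\mathbf b(p)\cdot\omega)\rho^2+\cN^2$, where
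\[
b_0=\frac{\ep m}{c_0(2n+c_1)}>0,\qquad\mathbf b=-\frac{\psi_1}{2nc_0}\,e(p)^T\vec H_S .
\]
In particular $\mathbf b(0)=0$.

\medskip
\noindent{\bf Step 4 (Summation).}
Set
\[
u=u_0+u_1+\sum_{j\ge2}\chi(\rho/\delta_j)u_j .
\]
The cutoffs are bounded in $\cA^0$ uniformly in $\delta_j$. So we can choose $\delta_j\downarrow0$ such that the derivatives $\partial_p^a\partial_\omega^b\partial_y^i$ of the $j$th term are bounded by $2^{-j}\rho^{j-i}$ whenever $a+b+i\le j$. Then $u-(u_0+\dots+u_j)\in\cA^{j+2}$ for every $j$. This proves \eqref{eq:u}, and Step 2 gives $\rho H[u]\in\cA^{j+1}$ for every $j$.
\end{proof}

\subsection{The Gauss map}
Let $\Sigma$ be the cone determined by the function $u$ of Proposition~\ref{prop:formal}. We extend $u$ by zero to $\{\rho=0\}$.

\begin{prop}\label{prop:gauss}
For all sufficiently small $\delta>0$ and all admissible $\lambda\le e^{-1/\delta}$, there is a one-homogeneous $\phi\in C^\infty(\{v'\ne0\})$ such that
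\[
H_{\Phi_0+\phi}=0\qquad\text{on }\Sigma\cap\{|p|<\delta/6,\ |y|<\delta/6\}.
\]
As $\delta\to0$, we have $\phi\to0$ in $C^\infty_{\rm loc}(\{v'\ne0\})$, uniformly in $\lambda$.
\end{prop}

\begin{proof}
We work where $|p|,|y|\le\delta$, so that $\rho\le2\delta$. The symbol $o(\cdot)$ refers to $\delta\to0$, uniformly in $\lambda$.

\medskip
\noindent{\bf Step 1 (Convexity).}
Let $\Xi=1+\rho^{-1}(\lambda/\rho)^M$. If $h\in\cN^0$, then
\[
|h|\le C|\log\rho|^C(\lambda/\rho)^{\vartheta/2}\le C|\log\rho|^C(\rho\,\Xi)^{\vartheta/(2M)}.
\]
It follows that
\begin{equation}\label{eq:small}
|h|=o(\Xi^{1/2})\qquad\text{for }h\in\cN^0+\cA^1 .
\end{equation}
By (C1), $D_y^2u_0\ge c\rho^{-1}(\lambda/\rho)^MI$. The term $b_0\rho^2$ in \eqref{eq:u} contributes $2b_0I$ to $D_y^2u$. Together with \eqref{eq:u0} and \eqref{eq:small}, this gives
\begin{equation}\label{eq:convex}
D_y^2u\ge c\,\Xi\,I,\qquad|\partial_{p,\omega}u_y|=o(\Xi^{1/2}).
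\end{equation}
Thus $u(p,\omega,\cdot)$ is uniformly convex on $\overline{B_\delta}$. When $\lambda(p)=0$, this follows by approximating a segment with segments that miss the origin.

Also, $u_y=\partial_yu_0+2b_0y+o(\delta)$. We have $|\partial_yu_0|\le\kappa$ everywhere, and $|\partial_yu_0|=\kappa+o(\delta)$ for $|y|=\delta$. Hence
\begin{equation}\label{eq:range}
\begin{aligned}
u_y\cdot\hat y&>\kappa+b_0\delta&&\text{for }|y|=\delta,\\
|u_y|&\le\kappa+\tfrac34b_0\delta&&\text{for }|y|\le\delta/3 .
\end{aligned}
\end{equation}
Let $\mathcal D=B^m_\delta\times\Sp^k\times B^{l+1}_{\kappa+b_0\delta}$. For $(p,\omega,w)\in\mathcal D$, let $y(p,\omega,w)$ minimize $u-w\cdot y$ on $\overline{B_\delta}$. The minimizer is unique, interior, and continuous in $(p,\omega,w)$. So $\rho$ is a continuous function on $\mathcal D$. Off the closed set $\mathcal B=\{\rho=0\}$ we have $w=u_y$. There the function $y$ is smooth, and \eqref{eq:convex} gives
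\begin{equation}\label{eq:Dy}
|Dy|\le C\,\Xi^{-1/2}.
\end{equation}
In particular, $\mathcal D\setminus\mathcal B$ parametrizes an open part $\Sigma_1'$ of $\Sigma\cap\{z_0=1\}$.

\medskip
\noindent{\bf Step 2 (The normal determines the point).}
On $\Sigma$, at $s=1$, the function $V=r-u$ satisfies
\[
\nabla V=\big(e(p)(\omega-\nabla_\omega u/u)+T,\ -u_y\big),
\]
where $T$ is tangent to $S$ at $\iota(p)$. Pair this with $\partial_sZ$ and $\partial_{p_i}Z$. Since $e^T\partial_ie$ is antisymmetric, we get
\begin{align*}
T\cdot\iota&=y\cdot u_y-u,\\
T\cdot\big(\partial_i\iota+u\,(\partial_ie)\omega\big)&=-u_{p_i}+\nabla_\omega u\cdot e^T(\partial_ie)\omega .
\end{align*}
By \eqref{eq:u0} and \eqref{eq:u}, the right sides lie in $\cN^1+\cA^2$, and so does $T$. Consequently
\begin{equation}\label{eq:gradV}
\nabla V=\big(e(p)\omega,-w\big)+\mathbf E,\qquad\mathbf E\in\rho\,\mathbf c(p,\omega)+\cN^1+\cA^2,
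\end{equation}
where $\mathbf c$ is smooth and $\mathbf c(0,\cdot)=0$, because $\mathbf b(0)=0$. At fixed $y$ we have $|\mathbf E|+|\partial_{p,\omega}\mathbf E|=o(1)$, while $|\partial_y\mathbf E|=o(\Xi^{1/2})$ by \eqref{eq:small}. By \eqref{eq:Dy}, the derivative of $\mathbf E$ as a function on $\mathcal D\setminus\mathcal B$ is $o(1)$. Moreover, $\mathbf E$ extends continuously by zero to $\mathcal B$. Integrating along geodesics shows that its Lipschitz constant on $\mathcal D$ is $o(1)$.

Consider the map $(p,\omega,w)\mapsto v'/|v'|$ with $v=(e(p)\omega,-w)$. It is a smooth embedding that does not depend on $\delta$. Indeed, \eqref{eq:normal} recovers first $p=-A(\eta)^{-1}\xi$, then $\tau=\eta\cdot q(p)$, and then $\omega$ and $w$. Hence its perturbation
\[
\gamma=(\nabla V)'/|(\nabla V)'|:\mathcal D\to\Sp^{N-2}
\]
is bi-Lipschitz onto its image, with uniform constants. Since $\dim\mathcal D=N-2$, the image is open by invariance of domain. Off $\mathcal B$, the map $\gamma$ is a diffeomorphism.

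\medskip
\noindent{\bf Step 3 (The correction).}
Apply Lemma~\ref{lem:lift} on $\Sigma_1'$ with
\[
\beta=-\frac1{N-2}\,\chi(6|p|/\delta)\,\chi(6|y|/\delta)\,H_{\Phi_0}.
\]
The resulting $\phi$ satisfies the asserted equation. It remains to extend it and to estimate it.

Regard $\gamma$ as a function of $(p,\omega,y)$. Its derivatives of each order are bounded by negative powers of $\rho$. Its inverse differential is bounded, by Step 2 and \eqref{eq:Dy}. So the derivatives of each order of $\gamma^{-1}$ are bounded by negative powers of $\rho$. The same holds for the cutoffs, because $\rho\le2\delta$. Proposition~\ref{prop:formal} and \eqref{eq:phi} now give
\begin{equation}\label{eq:flat}
|D^i\phi|\le C_{ij}\,\rho^j\qquad\text{for all }i,j,
\end{equation}
locally uniformly on $\{v'\ne0\}$, where $\rho$ is evaluated at $\gamma^{-1}(v'/|v'|)$.

Thus all derivatives of $\phi$ tend to zero as $v'/|v'|$ approaches $\gamma(\mathcal B)$, and $\phi$ extends smoothly by zero across this set. By \eqref{eq:range}, $\beta$ vanishes outside a compact subset of $\mathcal D$. So $\phi$ also extends smoothly by zero outside $\gamma(\mathcal D)$. The convergence $\phi\to0$ follows from \eqref{eq:flat} and $\rho\le2\delta$.
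\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the cross-section of Lemma~\ref{lem:cliff}, so that $N=m+5$. Let $\lambda\le e^{-1/\delta}$ be admissible, and define
\begin{equation}\label{eq:Phi}
\Phi(v)=\Phi_*(v)+\chi\Big(\frac{|v|}{2|\eta|}\Big)\big(\ep g(v)+\phi(v)\big).
\end{equation}
By choosing first $\ep$ and then $\delta$ small, independently of $\lambda$, we make $\Phi$ as close to $\Phi_*$ in $C^\infty(\Sp^{N-1})$ as we wish. In particular $\Phi$ is an integrand. Put
\[
\Omega=Z\big(\{s>0,\ |p|<\delta/6,\ |x|<\delta,\ |y|<\delta/6\}\big),\qquad E=\Omega\cap Z\big(\{r<u\}\big).
\]
Here a point with $x=0$ is counted in $\{r<u\}$ exactly when $\rho>0$. Since $u$ is Lipschitz, $E$ has locally finite perimeter. By \eqref{eq:gradV} and $\kappa\le1$, the cutoff in \eqref{eq:Phi} equals $1$ near the normals of $\Sigma\cap\Omega$. Hence $H_\Phi=0$ on $\Sigma\cap\Omega$.

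\medskip
\noindent{\bf Step 1 (Minimality).}
Let $\bn_\lambda=\bn(\cdot/\lambda(p))$, with $\bn_\lambda=\bn_0$ where $\lambda=0$. Write $d_\lambda=\dv_{x,y}D\Psi(\bn_\lambda)$ and
\[
w_\lambda=|D_{x,y}\bn_\lambda|+\frac1{r+u_0}.
\]
Scaling (C3), and passing to the limit when $\lambda=0$, we get
\begin{equation}\label{eq:modelsign}
\frac{r+u_0}{r-u_0}\,d_\lambda\ge c\,w_\lambda .
\end{equation}
In particular $\partial_rd_\lambda\ge c\rho^{-2}$ at $r=u_0$. By the derivative bounds in (C2), there is $a_0\in(0,\frac14)$, depending only on the cross-section, such that
\begin{equation}\label{eq:modelslope}
\partial_rd_\lambda\ge c\rho^{-2}\qquad\text{for }|r/u_0-1|\le a_0 .
\end{equation}

On $\Omega\setminus S$ define a field that does not depend on $s$ by
\begin{align*}
\widetilde\bn&=(e(p)\oplus I)\,\bn_\lambda(x,y)+\chi\big(4|r/u_0-1|\big)\,\mathbf k(p,\omega,y),\\
\mathbf k&=\nu(p,\omega,y)-(e(p)\oplus I)\,\bn_\lambda(u\omega,y).
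\end{align*}
It equals $\nu$ on $\Sigma$. We record why the dependence on $p$ is negligible. Where $\lambda>0$, we have $\partial_p\bn_\lambda=(\partial_p\ell)\,R\partial_R\bn_\lambda$. By (C2),
\[
|\partial_p\bn_\lambda|\le
\begin{cases}
C\ell^C(\lambda/R)^\theta\le C|\log R|^C,&R\ge\lambda/2,\\
C\ell^C\lambda\,|D_{x,y}\bn_\lambda|,&R\le\lambda/2 .
\end{cases}
\]
Thus $\bn_\lambda$ is $C^1$ in all variables on $\{R>0\}$, and $|\partial_p\bn_\lambda|=o(w_\lambda)$. Where $|r/u_0-1|\le\frac12$, property (C2) also shows that $\bn_\lambda\in\cA^0$, with $r/u_0$ as a smooth parameter. By \eqref{eq:u} and \eqref{eq:gradV}, it follows that $\mathbf k\in\cA^1$. In particular $\widetilde\bn$ is $C^1$ and does not vanish.

At $s=1$ we have $DZ=I+O(\delta)$, and the derivatives of $Z$ and $e$ are bounded. The chain rule therefore gives $\dv D\Phi(\widetilde\bn)=d_\lambda+\mathcal E$, where
\[
|\mathcal E|\le\ep'w_\lambda\ \text{ everywhere},\qquad
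|\partial_r\mathcal E|\le\ep'\rho^{-2}\ \text{ for }|r/u_0-1|\le a_0 .
\]
Here $\ep'=C\|\Phi-\Phi_*\|_{C^3(\Sp^{N-1})}+o(1)$, with $C$ independent of $\ep$ and $\delta$. Take $\ep$ and then $\delta$ small, so that $\ep'$ is small and $|u/u_0-1|<a_0$.

For $|r/u_0-1|\ge a_0$, inequality \eqref{eq:modelsign} shows that $\dv D\Phi(\widetilde\bn)$ has the sign of $r-u$. For $|r/u_0-1|\le a_0$, it is increasing in $r$ by \eqref{eq:modelslope}, and at $r=u$ it equals $H_\Phi=0$. So it has the sign of $r-u$ there as well. By homogeneity this holds for all $s>0$. Lemma~\ref{lem:subcal} shows that $E$ is a $\Phi$-minimizer in $\Omega$.

\medskip
\noindent{\bf Step 2 (The singular set).}
The set $\Omega$ does not depend on $\lambda$. Fix a ball $B=B(z_*,r_*)\subset\Omega$, and only now choose $\lambda$ as in \eqref{eq:lambda}, with $K'=\frac{r_*}2K$.

The boundary of $E$ is smooth off $S$. If $p\notin K'$, then $Z(s,p,0,0)$ is an interior point of $E$. If $p\in K'$, then $\lambda$ vanishes to infinite order at $p$. By \eqref{eq:u}, the blow-up of $E$ at $Z(s,p,0,0)$ is then a linear image of $\R^{m+1}\times\{r<\kappa t\}$, which is not a half-space. Therefore
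\[
\Sing E=\{Z(s,p,0,0):s>0,\ p\in K'\}.
\]
For $|p|<r_*/2$, the ray through $\iota(p)$ meets $B$ in a nonempty interval whose endpoints are smooth in $p$. Parametrize these intervals by $(0,1)$, and translate and dilate $B$ to $B_1^N$. This gives $\Theta$ and \eqref{eq:main}.

The last assertion follows from $\dim_{\mathcal H}(K\times(0,1))=\dim_{\mathcal H}K+1$ for nonempty $K$, since $B_1^m$ contains compact sets of every dimension in $[0,m]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Use the cross-section of Lemma~\ref{lem:area}. Then $N=m+12$ and $\Phi_*(v)=|v|$. The preceding proof applies without change, and the integrand \eqref{eq:Phi} is as close to $\Phi_*$ in $C^j(\Sp^{N-1})$ as required.
\end{proof}

\begin{rem}
Two features of the examples come from the method. The factor $(0,1)$ appears because Lemma~\ref{lem:lift} needs a cone. The integrands are not even, because the odd term $\ep g$ supplies the constant $b_0>0$ behind \eqref{eq:convex}. The correction $\phi$ vanishes to infinite order on a closed set, so the argument gives no information about analytic integrands. In particular, it does not settle Almgren's question for the Euclidean area itself.
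\end{rem}

\begin{rem}
Theorem~\ref{thm:main} reaches the dimension $N-4$ of the cylinders over Morgan's cone. Our singular sets lie in a smooth submanifold of that dimension, so the construction cannot go beyond it. It leaves open whether a singular set can have dimension strictly between $N-4$ and $N-3$, a question discussed in \cite{DM,DR}.
\end{rem}

\section*{Use of AI Tools}
This paper, including its proofs, was produced by an AI system. It has not been independently refereed.

\end{document}
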